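\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6.5in,9in}]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diag}{diag}
\newcommand{\HC}{\mathcal H}
\newcommand{\KC}{\mathcal K}
\newcommand{\FC}{\mathcal F}
\newcommand{\NC}{\mathcal N}
\newcommand{\PM}{\mathbb P}
\newcommand{\CM}{\mathbb C}
\newcommand{\FM}{\mathbb F}
\newcommand{\pH}{{}^p\!H}
\newcommand{\Sym}{\mathrm{Sym}}

\title{Murphy's law for Soergel bimodules in type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic zero an indecomposable Soergel bimodule has only scalar endomorphisms in degree zero. We show that in every positive characteristic, and already in type $A$, each finite dimensional split local algebra is a quotient of such an endomorphism ring. We also determine exactly which basic $\FM_p$-algebras occur in degree zero when one works modulo a set of indecomposable bimodules: the only constraints are to be split and to have a duality. For large $p$, arbitrary local algebras likewise occur as quotients of endomorphism rings of indecomposable tilting modules for $\mathrm{SL}_n$, and of indecomposable projective modules for symmetric groups.
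\end{abstract}

\maketitle

\section{Introduction}

Much of modular representation theory is governed by the indecomposable Soergel bimodules $B_w$ and the morphisms between them \cite{AR,RW}. In characteristic zero the ring $\End^\bullet(B_w)$ vanishes in negative degrees and consists of scalars in degree zero \cite{EW2}. Both statements fail in characteristic $p$, even for the symmetric group $S_n$. After early examples of Braden and Polo (see \cite[\S1.3]{JMW}), Williamson showed that $p$ can be exponentially large in $n$ and still produce new endomorphisms \cite{W}. Libedinsky and Williamson, who put forward the problem of describing these rings, found an endomorphism of negative degree for $p=2$ \cite{LW}, and McNamara found such endomorphisms for all $p$ \cite{Mc}. It is now known that every prime gives torsion in rank $O(\log p)$ \cite{GLTV}, and that for fixed $p$ almost all Schubert varieties have $p$-torsion \cite{BT}.

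These results concern characters, and hence the dimensions of endomorphism rings. They leave open which rings occur. The purpose of this paper is to show that, in a precise sense, all of them do.

Let $\Bbbk$ be a field of characteristic $p>0$ and let $\HC_n$ be the Hecke category of $S_n$ over $\Bbbk$. A finite dimensional algebra $A$ is \emph{elementary} if $A/\rad A\cong\Bbbk^r$ for some $r\ge1$.

\begin{thm}\label{thm:quotient}
Let $A$ be an elementary $\Bbbk$-algebra with $r$ simple modules, placed in degree zero. There are distinct $w_1,\dots,w_r\in S_n$ and a surjection of graded algebras
\[
\End^\bullet(B_{w_1}\oplus\dots\oplus B_{w_r})\twoheadrightarrow A .
\]
One can take $n\le c\log p$, where $c$ depends only on $\dim A$.
\end{thm}

In particular every finite dimensional local algebra with residue field $\Bbbk$ is a quotient of some $\End^0(B_w)$. The relations of $A$ can also be imposed inside the Hecke category. For $Z\subset S_n$ let $\HC_n/Z$ be the quotient of $\HC_n$ by the morphisms that factor through a sum of shifts of objects $B_z$ with $z\in Z$.

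\begin{thm}\label{thm:exact}
Let $\Bbbk=\FM_p$. For an elementary algebra $A$ the following are equivalent:
\begin{enumerate}
\item $A\cong\End^0_{\HC_n/Z}(B_{w_1}\oplus\dots\oplus B_{w_r})$ for some $n$, some $Z\subset S_n$ and some distinct $w_i\in S_n\setminus Z$;
\item $A$ has an anti-involution which induces the identity on $A/\rad A$.
\end{enumerate}
In this case one can again take $n\le c\log p$.
\end{thm}

For example, (1) holds for every commutative elementary algebra and for the group algebra of every finite $p$-group. Theorem \ref{thm:exact} is a ring theoretic counterpart of Polo's theorem on arbitrary Kazhdan-Lusztig polynomials \cite{Po}, and an instance of Murphy's law in the spirit of \cite{Vak}. We record two consequences. The first says that endomorphisms of negative degree satisfy no universal relations either.

\begin{cor}\label{cor:negative}
Fix $p$, even integers $d_1,\dots,d_m$ of any sign, and $N\ge1$. Some $B_w$ in type $A$ has endomorphisms $a_1,\dots,a_m$ of degrees $d_1,\dots,d_m$ such that the words of length at most $N$ in the $a_i$ are linearly independent.
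\end{cor}

\begin{cor}\label{cor:tilting}
For every $D$ there is $p_0$ with the following property. Over an algebraically closed field of characteristic $p>p_0$, every local algebra of dimension at most $D$ is a quotient of the endomorphism ring of an indecomposable tilting module for some $\mathrm{SL}_n$ with $n<p$. It is also a quotient of the endomorphism ring of an indecomposable projective module for some symmetric group.
\end{cor}

We prescribe the ring only in degree zero. Whether every evenly graded elementary algebra is a graded quotient as in Theorem \ref{thm:quotient} is left open. Our constant $c$ is enormous.

The proof adjoins parity sheaves one at a time. Each new sheaf has an intersection form whose entries are prescribed morphisms between the sheaves already built. The algebraic outline follows the work of Dlab and Ringel on abstract quasi-hereditary algebras \cite{DR1,DR2}, and the main task is to carry it out on Schubert varieties. Intersection forms are computed by Euler classes as in \cite{JMW,Mc}. The ``hubs'' of \S\ref{ss:euler} adapt the examples of Kashiwara-Saito, Polo and McNamara (see \cite{Mc}). Binary expansions are also used to reach rank $O(\log p)$ in \cite{GLTV}. Lemma \ref{lem:coefficient} is a variant of Valiant's universality of the permanent \cite{Val}, and Lemma \ref{lem:linearise} uses Higman's linearisation trick.

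\section{Soergel bimodules and models of Schubert singularities}

\subsection{The Hecke category and parity sheaves}\label{ss:parity}
By $\HC_n$ we mean the diagrammatic category of \cite{EW1} for the action of $S_n$ on $\Bbbk[x_1,\dots,x_n]$. By \cite[Part 3]{RW} it is equivalent to the category of $B\times B$-equivariant parity complexes on $\mathrm{GL}_n(\CM)$, where $B$ is a Borel subgroup. The object $B_w$ corresponds to the parity sheaf $\mathcal E_w$.

Let $\Omega$ be an open union of double cosets, and let $Z$ index the remaining ones. Restriction to $\Omega$ is surjective on morphisms between parity complexes, and the indecomposable parity complexes on $\Omega$ are the shifts of the $\mathcal E_w|_\Omega$ with $w\notin Z$ \cite[\S2.2]{JMW}. It follows that \emph{$\HC_n/Z$ is the category of parity complexes on $\Omega$}. Indeed, suppose that $f$ vanishes on $\Omega$, and choose $z\in Z$ with $\Omega\cup BzB$ open. On this larger set $f$ factors through the restriction of its source to $BzB$, which is a sum of shifts of the restriction of $\mathcal E_z$. Lift the two factors, subtract their composite from $f$, and repeat.

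The objects $B_w$ and their morphism spaces are compatible with field extension. From now on all sheaves and cohomology groups have coefficients in $k:=\FM_p$.

\subsection{Slices and models}
Let $L=\bigoplus L_i$ and $R=\bigoplus R_j$ be complex vector spaces of dimension $n$, each with an ordered decomposition into \emph{blocks}. Let $\Gamma=\Gamma_L\times\Gamma_R$ be the product of the two block upper triangular groups. It acts on $I:=\mathrm{Iso}(R,L)\cong\mathrm{GL}_n(\CM)$. A \emph{slice} is a smooth locally closed subvariety $S\subset I$ such that the action map $\Gamma\times S\to I$ is smooth, and such that some block diagonal cocharacter of $\Gamma$ preserves $S$ and contracts it to a point of $S$, its \emph{origin}.

Declare some of the blocks of $L$ and $R$ to be \emph{sources} and some to be \emph{targets}. To a source $X$ we attach the projective space of hyperplanes $H_X\subset X$, with class $c_1(X/H_X)$. To a target $X$ we attach the projective space of lines $l_X\subset X$, with class $c_1(l_X^\vee)$. For a block of dimension two these data agree, and the block counts as both a source and a target. Let $\Pi$ be the product of all these projective spaces. The group $\Gamma$ acts on $\Pi$ through its Levi quotient.

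A \emph{model} of \emph{size} $n$ is a smooth connected variety
\[
G=\overline G\cap(S\times\Pi),\qquad\text{where $\overline G\subset I\times\Pi$ is closed and $\Gamma$-stable.}
\]
We write $\pi:G\to S$ for the projection and put $\KC_G:=\pi_*k[\dim G]$. For example, take $L=R=\CM^{m+1}$ with one block on each side and $S=\{1\}$. Requiring $g\in I$ to match the two hyperplanes, or the two lines, makes $\PM^m$ a model. We may use it as a source or as a target, on either side.

\begin{lem}\label{lem:transfer}
Let $G$ be a model of size $n$ with $\KC_G$ perverse, and let $C_1,\dots,C_r$ be pairwise non-isomorphic indecomposable summands of $\KC_G$. There are $Z\subset S_n$ and distinct $w_i\notin Z$ such that $\End^\bullet_{\HC_n/Z}(\bigoplus B_{w_i})$ is non-negatively graded, with degree zero part $\End(\bigoplus C_i)$. This identification matches the summand $B_{w_i}$ with $C_i$.
\end{lem}

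\begin{proof}
Put $\Omega=\Gamma S$. The part of $\overline G$ over $\Omega$ is smooth, since $\Gamma\times G$ maps smoothly onto it. The direct image $\KC$ of its shifted constant sheaf is a self-dual $\Gamma$-equivariant perverse sheaf on $\Omega$, which restricts to a shift of $\KC_G$.

We claim that $\KC$ is parity. The intersection of two parabolic subgroups is connected, and its image in the Levi quotient of either is parabolic. Apply this first to the factors of $\Pi$ coming from $L$, and then to those coming from $R$. It shows that the stabiliser of $g\in\Omega$ has finitely many orbits on $\Pi$, each a fibre bundle whose base and fibre are parabolic orbits in flag varieties. Such spaces are simply connected and have no odd compactly supported cohomology. The fibre of $\overline G$ over $g$ is a union of these orbits, which proves the claim.

Next, $S\cap\overline{\Gamma g}$ is normal because Schubert varieties are normal, and connected because it contracts to the origin. Hence $S\cap\Gamma g$ is irreducible. As stabilisers are connected, $\Gamma\times S\to\Omega$ has connected fibres. Shifted pullback along a smooth surjection with connected fibres is fully faithful on perverse sheaves \cite[4.2.5]{BBD}, so $\End(\KC)=\End(\KC_G)$. Thus $C_i$ comes from an indecomposable perverse summand of $\KC$, which must be some $\mathcal E_{w_i}|_\Omega$. Now use \S\ref{ss:parity} and the absence of negative degree maps between perverse sheaves.
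\end{proof}

\subsection{Sewing}
The next lemma builds new models from old ones.

\begin{lem}\label{lem:sew}
Let $G$ and $G'$ be models of sizes $n$ and $n'$. Shuffle the blocks of $R$ with those of $R'$. Choose a set of \emph{edges} $X\to X'$, where $X$ is a source in $R$ and $X'$ is a target in $R'$ that immediately follows $X$. Then the total space of
\[
\bigoplus_{X\to X'}\Hom(X/H_X,\,l_{X'})
\]
over $G\times G'$ is a model of size $n+n'$, with the same sources and targets. Its slice is $S\times S'\times\mathfrak n$ for a vector space $\mathfrak n\supset\bigoplus_{X\to X'}\Hom(X,X')$, and its projection is the evident map. The same holds with $L,L'$ in place of $R,R'$.
\end{lem}

\begin{proof}
Order the blocks of $L\oplus L'$ with those of $L$ first, and those of $R\oplus R'$ by the shuffle. Let $\Gamma''$ and $I''$ be the resulting group and variety. Write $\Hom(R,R')=\mathfrak n\oplus\mathfrak n_0$, where $\mathfrak n$ consists of the components from a block to a later block, and $\mathfrak n_0$ of the others. Let $O\subset I''$ be the open set on which the component $R'\to L'$ is invertible. Its elements are uniquely of the form
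\[
(1+u)\diag(g,g')(1+\Phi),\qquad u\in\Hom(L',L),\quad g\in I,\quad g'\in I',\quad \Phi\in\Hom(R,R').
\]
Define $S''$ by $u=0$, $g\in S$, $g'\in S'$ and $\Phi\in\mathfrak n$.

Let $\Gamma_0\subset\Gamma''$ be generated by $\Gamma\times\Gamma'$, $1+\Hom(L',L)$ and $1+\mathfrak n_0$. It preserves $O$. The last two groups act by translating $u$ and $\Phi$. The quotient of $O$ by them is a $\Gamma\times\Gamma'$-equivariant vector bundle on $I\times I'$, whose restriction to $S\times S'$ is $S''$. Therefore $\Gamma_0\times S''\to O$ is smooth, and so is $\Gamma''\times S''\to I''$. To contract $S''$, combine the two given cocharacters with a high power of the one that scales $L'$ and $R'$. Hence $S''$ is a slice.

Let $W\subset O\times\Pi\times\Pi'$ be the closed set where $(g,f)\in\overline G$, $(g',f')\in\overline{G'}$ and
\[
\Phi\in\mathfrak m:=\mathfrak n_0\oplus\bigoplus_{X\to X'}\Hom(X/H_X,l_{X'}).
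\]
Here $(f,f')\in\Pi\times\Pi'$ records the hyperplanes and lines. The part of $W$ over $S''$ is the required total space. Since the ends of each edge are adjacent in the shuffle, $W$ is stable under $\Gamma_0$.

A complement to $\mathrm{Lie}\,\Gamma_0$ in $\mathrm{Lie}\,\Gamma''$ consists of the $\psi\in\Hom(R',R)$ that send each block to earlier blocks. Modulo $\epsilon^2$ we have
\[
(1+\Phi)(1+\epsilon\psi)=(1+\epsilon\psi)\diag(1-\epsilon\psi\Phi,\;1+\epsilon\Phi\psi)\,(1+\Phi-\epsilon\Phi\psi\Phi).
\]
The first factor on the right only changes $u$. If $\Phi\in\mathfrak m$, then $\Phi$ moves a block forward by at most one place, and only along an edge. So $\psi\Phi$ and $\Phi\psi$ are block upper triangular. A non-zero diagonal block of $\psi\Phi$ sits at a source $X$ and kills $H_X$. A non-zero diagonal block of $\Phi\psi$ sits at a target $X'$ and has image $l_{X'}$. Thus these maps lie in the Lie algebras of the stabilisers of $f$ and $f'$. For the same reason $\Phi\psi\Phi\in\mathfrak m$. Hence all of $\mathrm{Lie}\,\Gamma''$ is tangent to $W$, and the closure of $W$ is $\Gamma''$-stable.

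The last assertion follows by applying $g\mapsto g^{-1}$.
\end{proof}

With no edges, the lemma says that products of models are models. An edge whose ends have classes $x$ and $y$ contributes a line bundle with Euler class $-(x+y)$. We always regard an old slice as closed in the new one, by putting the other coordinates at the origin, and we extend sheaves by zero.

\subsection{Intersection forms}
We call the points of $G\times_SG$ \emph{pairs}. A \emph{marked model of amplitude $d\ge0$} is a model with a set of marked sources such that
\begin{enumerate}
\item[(M1)] $\dim G\times_SG\le\dim G+d$;
\item[(M2)] the pairs of distinct points that agree at all marked sources form a set of dimension less than $\dim G$.
\end{enumerate}
For example $\PM^m$, marked as a source, has amplitude $m$. By (M1) the perverse cohomology of $\KC_G$ lies in degrees $[-d,d]$. Put $P_\pm(G):=\pH^{\pm d}(\KC_G)$. A class in $H^{2d}(G)$ induces a morphism $P_-(G)\to P_+(G)$. We call this morphism a \emph{form} if the class is a polynomial in the classes of the marked sources. For a product of marked models the amplitudes add, the objects $P_\pm$ are external tensor products, and tensor products of forms are forms.

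\begin{lem}\label{lem:euler}
Let $G$ have amplitude $d$, let $T$ be a product of projective spaces, and let $E$ be the total space of a vector bundle $\NC$ on $G\times T$. Let $i:S\hookrightarrow S'$ be a closed embedding and $E\to S'$ a proper map extending $G\times T\to S$, such that the preimage of $S$ is the zero section. Let $\KC_E$ be the direct image of $k[\dim E]$ and put $\delta=d+\dim T-\operatorname{rk}\NC$. Then
\[
\pH^{-\delta}(i^!\KC_E)=P_-(G),\qquad \pH^{\delta}(i^*\KC_E)=P_+(G),
\]
and for $\xi\in H^{2\delta}(E)$ the composite
$P_-(G)\to\pH^{-\delta}(\KC_E)\xrightarrow{\ \xi\ }\pH^{\delta}(\KC_E)\to P_+(G)$
is induced by $\int_T\xi\,e(\NC)$.
\end{lem}

\begin{proof}
By base change and the Thom isomorphism, $i^!\KC_E$ and $i^*\KC_E$ are the shifts of $\KC_G\otimes H^*(T)$ by $\dim T-\operatorname{rk}\NC$ and $\dim T+\operatorname{rk}\NC$. The natural map between them is multiplication by $e(\NC)$. The lowest perverse cohomology of the first is $P_-(G)\otimes H^0(T)$, and the highest of the second is $P_+(G)\otimes H^{\mathrm{top}}(T)$.
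\end{proof}

\section{Existence of Soergel bimodules with prescribed endomorphisms}

\subsection{Strategy of the proof}
A \emph{complete model} is a marked model $G$ together with
\begin{itemize}
\item an identification $P_-(G)=P_+(G)=:P$ and an anti-involution $*$ of $\End(P)$;
\item a vector space $\FC\subset\End(P)$ of self-adjoint forms, which contains $1$ and generates $\End(P)$ as an algebra.
\end{itemize}
A point is a complete model, with $\End(P)=k$. By an \emph{object} of a complete model we mean the image of a self-adjoint idempotent endomorphism of some $P^m$. The operation $*$ extends to morphisms between objects. Everything will follow from the next statement, which is proved in \S\S\ref{ss:conic}--\ref{ss:proof}.

\begin{prop}\label{prop:step}
Let $Q\subset P^m$ be an object of a complete model $G$. Let $h=u^*\sigma u$, where $u:Q\to P^{m'}$ is a morphism and $\sigma$ is a symmetric matrix over $k$. There is a complete model $\widehat G$, whose objects include those of $G$ with the same $*$, such that:
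\begin{enumerate}
\item $\widehat G$ has an object $C$ and a monomorphism $\iota:Q\to C$, with $\iota^*$ an epimorphism, satisfying
\begin{gather}
\iota^*\iota=h,\qquad \End(C)=k\oplus\iota\End(Q)\iota^*,\label{eq:end}\\
\Hom(M,C)=\iota\Hom(M,Q),\qquad\Hom(C,M)=\Hom(Q,M)\iota^*\label{eq:hom}
\end{gather}
for all objects $M$ of $G$;
\item there is a model $\widetilde G$ over the same slice as $\widehat G$ such that $\KC_{\widetilde G}$ is perverse and has every indecomposable summand of every object of $\widehat G$ as a summand.
\end{enumerate}
The size grows by at most $c\log p$. The constant $c$, and the amplitude, number of marked sources and dimension of $\End(P_-)$ for $\widehat G$, are bounded in terms of $m$, $m'$ and these three numbers for $G$.
\end{prop}

We first deduce the two theorems. For a finite set $J$ let $\Lambda_N$ be the free algebra on letters $y_{ab}$, with $a,b\in J$, modulo the words of length greater than $N$.

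\begin{lem}\label{lem:free}
For $N\ge1$, some complete model has objects $M_{N-1},M_N$ and morphisms $\iota_a:M_{N-1}\to M_N$, for $a\in J$, such that $y_{ab}\mapsto\iota_a\iota_b^*$ is an isomorphism $\Lambda_N\cong\End(M_N)$.
\end{lem}

\begin{proof}
Start from a point, with $M_0=P$. Proposition \ref{prop:step} with $Q=M_0^J$ and $h=0$ gives $M_1$. Given $M_N$, apply it with $Q=M_N^J$ and $h=(y_{ab})$. This is allowed, as $h=u^*u$ for $u=(\iota_b^*):Q\to M_{N-1}$. Let $M_{N+1}$ be the new object, let $\kappa_a$ be the components of the new monomorphism, and put $z_{ab}=\kappa_a\kappa_b^*$. Since $\kappa_a^*\kappa_b=y_{ab}$, we have
\begin{equation}\label{eq:words}
z_{a_1b_1}z_{a_2b_2}\cdots z_{a_lb_l}=\kappa_{a_1}\,y_{b_1a_2}\cdots y_{b_{l-1}a_l}\,\kappa_{b_l}^*.
\end{equation}
By \eqref{eq:end}, the words of length at most $N+1$ form a basis of $\End(M_{N+1})$, and longer words vanish.
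\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quotient}]
Take $N=\dim A$ and $J=J_1\sqcup\dots\sqcup J_r$ with $|J_i|=2N$. Continuing from Lemma \ref{lem:free}, adjoin successively objects $C_1,\dots,C_r$, using $Q_i=M_N^{J_i}$ and $h_i=(y_{ab})_{a,b\in J_i}$. Put $M=\bigoplus C_i$ and let $\kappa_a:M_N\to M$ be the resulting maps. By \eqref{eq:end} and \eqref{eq:hom},
\[
\End(M)=k^r\oplus\bigoplus_{a,b\in J}\kappa_a\Lambda_N\kappa_b^* .
\]
Here $\kappa_a^*\kappa_b$ is $y_{ab}$ if $a$ and $b$ lie in the same $J_i$, and zero otherwise. The second summand is a nilpotent ideal, so the $C_i$ are indecomposable and pairwise non-isomorphic.

Set to zero all letters $y_{ab}$ with $a$ and $b$ in different parts. By \eqref{eq:words}, the resulting quotient of $\End(M)$ is a path algebra modulo paths of length greater than $N+1$. Its quiver has vertices $1,\dots,r$ and an arrow $z_{ab}=\kappa_a\kappa_b^*$ from $j$ to $i$ for each $(a,b)\in J_i\times J_j$. Choose a complete set of primitive orthogonal idempotents $e_i$ in $A$, and send these arrows to a spanning set of $e_i(\rad A)e_j$. This gives a surjection $\Bbbk\otimes\End(M)\to A$. Now apply Proposition \ref{prop:step}(2) and Lemma \ref{lem:transfer}. The number of steps and all their parameters are bounded in terms of $\dim A$, which gives the bound on $n$.
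\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
In a finite dimensional algebra with an anti-involution, a self-adjoint idempotent modulo the radical lifts to a self-adjoint idempotent: take any lift $x$ and then a suitable polynomial in $xx^*$.

Assume (1). Flipping diagrams gives an anti-involution on morphisms between Bott-Samelson objects. For a reduced expression of $w$, the summand $B_w$ has multiplicity one. It corresponds to the character of the degree zero endomorphism ring obtained by working modulo lower terms, and this character is flip invariant. So every $B_w$ is the image of a self-adjoint idempotent. The flip therefore descends to $\HC_n/Z$ and fixes the identity of each $B_{w_i}$, which gives (2).

Assume (2). We may choose the $e_i$ self-adjoint. In the previous proof $z_{ab}^*=z_{ba}$. Choose a basis of each $e_i(\rad A)e_j$, and assign to each basis vector $g$ a pair $(a,b)\in J_i\times J_j$ with $a\ne b$, using no unordered pair twice. Send $z_{ab}$ to $g$, send $z_{ba}$ to $g^*$, and send the other arrows to zero. The resulting surjection $\End(M)\to A$ commutes with $*$, so its kernel $\mathfrak a\subset\rad\End(M)$ is stable under $*$.

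Let $\phi_1,\dots,\phi_s$ span $\mathfrak a$. Adjoin one more object $C$, using
\[
Q=M^{2s},\qquad h=\bigoplus_j\begin{pmatrix}0&\phi_j\\ \phi_j^*&0\end{pmatrix}.
\]
Each block of $h$ has the permitted shape, with $u=\diag(1,\phi_j)$ and $\sigma$ exchanging the two summands. As $h$ lies in the radical, \eqref{eq:end} shows that $C$ is indecomposable. By \eqref{eq:hom}, the endomorphisms of $M$ that factor through a power of $C$ form the span of $\Hom(Q,M)\,h\,\Hom(M,Q)$, which is $\mathfrak a$. In particular $C$ is not isomorphic to any $C_i$.

Apply Lemma \ref{lem:transfer} to $C_1,\dots,C_r,C$, and add the label of $C$ to $Z$. Non-zero shifts of $C$ contribute nothing in degree zero, as the grading is non-negative. The degree zero endomorphism ring is therefore $\End(M)/\mathfrak a\cong A$.
\end{proof}

\subsection{The models $K_0$ and $K$}\label{ss:conic}
Take $L=R=\CM^5$, with blocks
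\[
L_1=\langle e_1,e_2,e_3\rangle,\quad L_2=\langle e_4,e_5\rangle,\qquad R_1=\langle e_1,\dots,e_4\rangle,\quad R_2=\langle e_5\rangle.
\]
The set $\{1+v : v\in\Hom(L_1,R_2)\}$ is transverse to the $\Gamma$-orbit of $1$ and is contracted by scaling $e_5$, so it is a slice. Declare $L_1,L_2,R_1$ to be sources, with classes $x,a,b$. A point of $I\times\Pi$ determines the following subspaces of $L$: a plane $H\subset L_1$, a hyperplane $E\supset L_1$, and a hyperplane $V'$ of $V:=gR_1$. Define
\[
K_0=\{H\subset V\},\qquad K=\{H\subset V'\subset E\},
\]
where $K_0$ uses only the source $L_1$. Then $K_0=\{v|_H=0\}$ is the line bundle over $\PM^2$ with Euler class $-x$. Forgetting $V'$ exhibits $K$ as the blow-up of $K_0\times\PM^1$ along $\{v=0\}\times\{E=R_1\}$. So both are models. The map $K\to K_0$ has fibres of dimension one. With all sources marked, $K_0$ has amplitude $1$ and $K$ has amplitude $2$. In both cases the bound in (M1) is strict over $v\ne0$.

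The exceptional divisor $\Theta_1=\{E=V\}$ is the zero locus of $V/V'\to L/E$, so
\begin{equation}\label{eq:exceptional}
[\Theta_1]=a-b.
\end{equation}
The fibre $\{v=0\}$ of $K$ is a divisor of class $-x$. Its components are $\Theta_1$ and $\Theta_2=\{V'=L_1\}$, which are $\PM^1$-bundles over $\PM^2$ meeting transversally in a section. Thus $P_-(K)$ and $P_+(K)$ are skyscraper sheaves with stalk $k^2$, and a class $\xi$ acts by the matrix $\bigl(\int\xi[\Theta_i][\Theta_j]\bigr)$. The class $a$ vanishes on $\Theta_1$ and has degree one on the fibres of $\Theta_2$, and the opposite holds for $b$. Using $[\Theta_1]+[\Theta_2]=-x$ and $x^3=0$ we find
\[
x^2\mapsto\begin{pmatrix}-1&1\\1&-1\end{pmatrix},\qquad
xb\mapsto\begin{pmatrix}-1&0\\0&0\end{pmatrix},\qquad
xa\mapsto\begin{pmatrix}0&0\\0&-1\end{pmatrix}.
\]
These span the space $\Sym$ of symmetric $2\times2$ matrices, which generates the full matrix algebra. Consequently, \emph{if $(G,P,\FC)$ is complete, then so is $(G\times K^N,\,P^{2^N},\,\FC\otimes\Sym^{\otimes N})$.}

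\subsection{Prescribing an Euler class}\label{ss:euler}
In this subsection $G$ is a marked model of amplitude $d\ge1$ with $m\ge1$ marked sources. We use the same letter for a projective space and for its class.

\begin{lem}\label{lem:linear}
Let $\ell$ be a $k$-linear combination of the marked classes. Repeated sewing produces a model $G'$ with the following properties.
\begin{enumerate}
\item $G'$ is the total space of a bundle $\NC$ of rank $\dim T+1$ on $G\times T$, for a product $T$ of projective spaces, and the preimage of $S$ is the zero section.
\item $\int_Te(\NC)=\lambda\ell$ for some $\lambda\in k^\times$.
\item With the marked sources of $G$, the model $G'$ has amplitude $d-1$. Its pairs of distinct points that do not lie over $S$ form a set of dimension less than $\dim G'+d-1$.
\end{enumerate}
The size grows by $O(m\log p)$.
\end{lem}

\begin{proof}
Choose $q\in\{2,3\}$ prime to $p$, and the least $s\ge0$ with $2^{s+1}\ge p$. We attach a graph whose new vertices are the factors of $T$. Signs of Euler classes will be ignored.

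A \emph{wire} between two targets $a$ and $z$ consists of two copies $b,c$ of $\PM^1$, an edge between them, and edges $b\to a$ and $c\to z$. To add a wire, first sew $b$ and $c$ together, in the order in which $a$ and $z$ occur in $R$. Then use the result as the first factor in Lemma \ref{lem:sew}, placing $b$ just before $a$ and $c$ just before $z$. Integrating its Euler class over $b$ and $c$ gives
\[
\int(a+b)(b+c)(c+z)=a+z .
\]
An \emph{arm} from a source $x$ to a target $z$ consists of a new target $a=\PM^q$, an edge $x\to a$, and $q$ wires between $a$ and $z$. The edge can be sewn whether $x$ lies in $L$ or in $R$. An arm integrates to
\[
\int_{\PM^q}(x+a)(a+z)^q=x+qz.
\]
A \emph{hub} consists of a new target $z=\PM^{M-1}$ and $M$ arms ending at $z$, from sources $x_1,\dots,x_M$ which need not be distinct. It integrates to $q^{M-1}(x_1+\dots+x_M)$.

Now take new sources $t_1,\dots,t_s$, each a $\PM^1$, and hubs numbered $0,\dots,s$. Hub $i$ has $2q$ arms from $t_i$ if $i\ge1$, and $q$ arms from $t_{i+1}$ if $i<s$. It also has $q+\beta_{i,x}$ arms from each marked source $x$, where $\beta_{i,x}\in\{0,1\}$. This gives (1) and the bound on the size. Put $X_i=\sum_x(q+\beta_{i,x})x$ and $t_0=t_{s+1}=0$. Up to a unit, $\int_Te(\NC)$ equals
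\[
\int_{(\PM^1)^s}\prod_{i=0}^s(X_i+2q\,t_i+q\,t_{i+1})=q^s\sum_{i=0}^s2^{s-i}X_i .
\]
As $2^{s+1}\ge p$, we can choose the $\beta_{i,x}$ so that the last sum is $\ell$. This gives (2).

For (3), sort the pairs of $G'$ by the set of vertices at which the two points agree. Put $[y]=1$ if they agree at the vertex $y$, and $[y]=0$ otherwise. The two points carry the same linear map on each edge. This map varies in a line if they agree at both ends of the edge, and is zero otherwise. So the pairs with a given pattern map to $G\times_SG$ with fibres of dimension at most $2\dim T+\gamma$, where
\[
\gamma=\sum_{\text{new edges }y\to y'}[y][y']-\sum_{\text{new vertices }y}[y]\dim y.
\]
We bound the contributions to $\gamma$ in turn.
\begin{itemize}
\item A wire contributes $[a][b]+[b][c]+[c][z]-[b]-[c]\le[a][z]$. The value $1$ requires $[b]=[c]=1$. If $[a]=[z]=0$, the contribution is negative unless $[b]=[c]=0$.
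\item An arm therefore contributes at most $[a]([x]+q[z]-q)\le[x][z]$. The value $1$ requires agreement at all its vertices. If $[z]=0$ then, as $q\ge2$, the contribution is negative unless the points disagree at all the new vertices of the arm.
\item A hub with $[z]=1$ contributes at most $1$ minus the number of its arms with $[x]=0$. A hub with $[z]=0$ contributes a negative amount unless the points disagree at all its new vertices, in which case it contributes $0$.
\item The vertex $t_i$ contributes $-[t_i]$.
\end{itemize}
Note that $\dim G'=\dim G+2\dim T+1$.

Suppose first that the points disagree at some marked source. This source has at least two arms to every hub, so $\gamma<0$ unless the points disagree at every new vertex. In the latter case $\gamma=0$ and the pair lies over $S$. By (M1) these pairs have dimension at most $\dim G'+d-1$, with strict inequality away from $S$.

Suppose now that the points agree at all marked sources. A hub contributes at most $1$, and equality requires agreement at the adjacent $t_i$. A proper subset of the hubs with $j$ elements is adjacent to at least $j$ of the $t_i$. Hence $\gamma\le1$, with equality only if the points agree at every new vertex. By (M2) for $G$, the pairs of distinct points in this case have dimension less than $\dim G'$. This gives (M2) for $G'$ and completes the proof of (3).
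\end{proof}

\begin{lem}\label{lem:coefficient}
Let $F\in k[x_1,\dots,x_m]$ be homogeneous of degree $d\ge1$. There is a monomial $\mu$ in new variables, and a product of $d+\deg\mu$ linear forms in the old and new variables, in which the coefficient of $\mu$ is $F$. The degree of $\mu$ is bounded in terms of $m$ and $d$.
\end{lem}

\begin{proof}
This is clear for a scalar multiple of a monomial, so it suffices to treat a sum $F+F'$. Suppose that $F$ and $F'$ are the coefficients of $\mu$ and $\mu'$ in products $\Psi$ and $\Psi'$, with disjoint sets of new variables. Then $F+F'$ is the coefficient of $\mu\mu'$ in
\[
\mu'\Psi+\mu\Psi'=\alpha_1\cdots\alpha_N+\beta_1\cdots\beta_N ,
\]
where the $\alpha_j$ and $\beta_j$ are linear forms. After multiplying by a further variable we may assume $N\ge2$. Put $\chi(\alpha,u)=\alpha^2+\alpha u+u^2$, and take new variables $u_j$ indexed by $\mathbb Z/N$. The displayed sum is the coefficient of $u_1\cdots u_N$ in
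\[
\prod_j\bigl(\chi(\alpha_j,u_j)+\chi(\beta_j,u_{j+1})\bigr).
\]
Indeed, terms containing some $u_j^2$ cannot contribute, so each factor must supply exactly one $u$. There are just two ways to do this without repetition. Finally,
\[
(z+\alpha)(z+u)(z-\alpha-u)=z^3-\chi(\alpha,u)z-\alpha u(\alpha+u).
\]
So, up to sign, the $j$th factor is the coefficient of $z_j^4$ in a product of six linear forms, for another new variable $z_j$.
\end{proof}

\begin{prop}\label{prop:polynomial}
Let $F$ be a homogeneous polynomial of degree $d$ in the marked classes. Let $S_0\subset S$ be closed, and suppose that the pairs not lying over $S_0$ have dimension less than $\dim G+d$. Repeated sewing produces a marked model $\widetilde G$ of amplitude $0$, whose marked sources include those of $G$, such that:
\begin{enumerate}
\item $\widetilde G$ is the total space of a bundle $\NC$ of rank $\dim T+d$ on $G\times T$, for a product $T$ of projective spaces, and the preimage of $S$ is the zero section;
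\item $\int_Te(\NC)=\lambda F$ for some $\lambda\in k^\times$;
\item the pairs of distinct points not lying over $S_0$ have dimension less than $\dim\widetilde G$.
\end{enumerate}
The size grows by at most $c\log p$. The constant $c$ and the number of marked sources are bounded in terms of $m$ and $d$.
\end{prop}

\begin{proof}
Let $\mu=\prod y_j^{n_j}$ be as in Lemma \ref{lem:coefficient}, and multiply $G$ by marked sources $y_j=\PM^{n_j}$. The amplitude becomes $d+\deg\mu$, and integration over the new factors extracts the coefficient of $\mu$. Apply Lemma \ref{lem:linear} once for each linear form. This gives (1), (2) and the bounds.

For (3) we claim that, at a stage $G'$ of amplitude $d'$, the pairs of distinct points not over $S_0$ have dimension less than $\dim G'+d'$. This holds at the start. Suppose it holds at a stage with $d'\ge1$; then the diagonal obeys the same bound. At the next stage, the pairs not over the slice of $G'$ are covered by Lemma \ref{lem:linear}(3). The others lie in the zero section, and their dimension has grown by one less than the dimension of the model. This proves the claim.
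\end{proof}

\subsection{Linearisation}
We return to the setting of Proposition \ref{prop:step}.

\begin{lem}\label{lem:linearise}
There are an integer $N$, an element $H\in\FC\otimes\Sym^{\otimes N}$, an object $Q'$ having $P$ as a summand, and an isomorphism $\theta:Q\oplus Q'\to P^{2^N}$, such that $\theta^*H\theta=h\oplus h'$ with $h'$ invertible. The integer $N$ is bounded in terms of $m$, $m'$ and $\dim\End(P)$.
\end{lem}

\begin{proof}
Write $Q=eP^m$. Replacing $u$ by $(ue,1-e)$ and $\sigma$ by $\sigma\oplus1$, we may assume $Q=P^m$.

We use the following observation twice. Let $H_0$ be self-adjoint on $M\oplus M'$, and let $c=(c_1,c_2):M\oplus M'\to M'$ with $c_2$ invertible. Let $h_0$ be the pullback of $H_0$ along $(1,-c_2^{-1}c_1):M\to M\oplus M'$. Then
\begin{equation}\label{eq:lagrange}
\begin{pmatrix}H_0&c^*\\c&0\end{pmatrix}\quad\text{is congruent to}\quad h_0\oplus\begin{pmatrix}h_1&c_2^*\\c_2&0\end{pmatrix},
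\end{equation}
where $h_1$ is the restriction of $H_0$ to $M'$, and the last block is invertible. To see this, first change coordinates so that $c_1=0$, and then use $c_2$ to clear the entries between $M$ and $M'$.

The entries of $u$ are linear combinations of words of length at most $\dim\End(P)$ in a basis of $\FC$. So $u$ can be evaluated in a bounded number of steps, each defining a new variable as a sum of elements of $\FC$ applied to earlier variables, with the last $m'$ variables as output. These equations form a matrix $c$ over $\FC$ with $c_2$ unitriangular. Let $H_0$ be $\sigma$ on the output variables and zero elsewhere. Then $h_0=h$. The left side of \eqref{eq:lagrange} is a symmetric matrix $H_1$ over $\FC$, say with $l$ rows.

Let $U=(k^2)^{\otimes l}$, with its basis of binary strings, and let $\varpi$ be the projection onto the span of the $l$ strings with a single $1$. The space $\Sym^{\otimes l}$ contains all diagonal matrices. Put $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in places $i\ne j$ and $\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$ elsewhere. The compression of this tensor to $\varpi U$ is the sum of matrix units $E_{ij}+E_{ji}$. Hence $H_1$ is the compression of some $H_2\in\FC\otimes\Sym^{\otimes l}$. Put
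\[
H=\begin{pmatrix}H_2&1-\varpi\\1-\varpi&\varpi\end{pmatrix}\in\FC\otimes\Sym^{\otimes(l+1)}.
\]
By \eqref{eq:lagrange}, $H$ is congruent to the direct sum of $H_1$, an invertible block and the identity of $P^l$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}\label{ss:proof}
Take $N$, $H$ and $\theta$ from Lemma \ref{lem:linearise}. By \S\ref{ss:conic} the model $G'=G\times K^N$ is complete, with $P'=P^{2^N}$ and $\FC'=\FC\otimes\Sym^{\otimes N}$. Let $d$ be its amplitude and $S'$ its slice. Choose polynomials $F_0,F_1,\dots,F_s$ of degree $d$ in its marked classes such that $F_0$ induces $H$ and the others induce a basis $f_1,\dots,f_s$ of $\FC'$.

\emph{Step 1: the new perverse sheaf.} The model $G'\times K_0\times(\PM^1)^s$ has amplitude $d+1+s$. Let $x$ be the marked class of $K_0$, and $t_1,\dots,t_s$ those of the last factors. Apply Proposition \ref{prop:polynomial} with $S_0=S'$ and
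\[
F=x\,t_1\cdots t_s\,F_0+\sum_{i=1}^s x^2F_i\prod_{j\ne i}t_j .
\]
We obtain a model $\widetilde G$, and $Y:=\KC_{\widetilde G}$ is perverse. Let $D\subset\widetilde G$ be the preimage of the zero section of $K_0$. It is a smooth divisor of class $-x$. Both $D$ and $\widetilde G$ are vector bundles over $G'\times\PM^2\times(\PM^1)^s\times T$, with Euler classes $e(\NC)$ and $-x\,e(\NC)$. So Lemma \ref{lem:euler} applies to them, with $\delta=1$ and $\delta=0$ respectively. In both applications we divide the identification $P_+(G')=P'$ by the scalar $\lambda$ of Proposition \ref{prop:polynomial}, and so may assume $\lambda=1$.

For $\widetilde G$, the lemma identifies $P'$ with the largest subobject of $Y$ supported on $S'$, and also with the largest such quotient. The resulting maps $\eta_0:P'\hookrightarrow Y$ and $\rho:Y\twoheadrightarrow P'$ satisfy $\rho\eta_0=-H$. Put $\eta=-\eta_0$ and $\eta^*=\rho$, so that $\eta^*\eta=H$. For any perverse sheaf $M$ on $S'$ we have
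\begin{equation}\label{eq:homY}
\Hom(M,Y)=\eta\Hom(M,P'),\qquad\Hom(Y,M)=\Hom(P',M)\eta^*.
\end{equation}
On the complement of $S'$, the endomorphisms of $Y$ are given by the Borel-Moore homology in degree $2\dim\widetilde G$ of the variety of pairs. By Proposition \ref{prop:polynomial}(3) this is spanned by the diagonal. So any endomorphism of $Y$ differs from a scalar by one whose image is supported on $S'$, and
\begin{equation}\label{eq:endY}
\End(Y)=k\oplus\eta\End(P')\eta^*.
\end{equation}
Since $H^*=H$, equations \eqref{eq:homY} and \eqref{eq:endY} show that $*$ extends to an anti-involution of $\End(Y\oplus P')$ which fixes $1_Y$ and exchanges $\eta$ with $\eta^*$.

\emph{Step 2: the new complete model.} Repeat the same sewings with $K$ in place of $K_0$. The result is a model $\widehat G=\widetilde G\times_{K_0}K$ over the same slice. Mark the sources of $\widetilde G$ together with $a$ and $b$. The fibres of $\widehat G\to\widetilde G$ have dimension one, and their points are separated by $a$ and $b$. Hence $\widehat G$ is a marked model of amplitude $1$.

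It is the blow-up of $\widetilde G\times\PM^1$ along $D\times\{\mathrm{pt}\}$, so
\[
\KC_{\widehat G}=\bigl(Y\otimes H^*(\PM^1)\bigr)[1]\oplus\KC_D ,
\]
where $\KC_D$ is the direct image of $k[\dim D]$. By Proposition \ref{prop:polynomial}(3), $\KC_D$ is perverse away from $S'$. Lemma \ref{lem:euler} then gives $\pH^{\pm1}(\KC_D)=P'$, and therefore
\[
P_-(\widehat G)=P_+(\widehat G)=Y\oplus P'.
\]
We claim that the following linear classes induce the indicated forms:
\begin{equation}\label{eq:forms}
a\mapsto\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
t_i\mapsto\begin{pmatrix}0&0\\0&f_i\end{pmatrix},\qquad
a-b\mapsto\begin{pmatrix}0&\eta\\ \eta^*&-H\end{pmatrix}.
\end{equation}
The classes $a$ and $t_i$ come from $\widetilde G\times\PM^1$, so they respect the decomposition. The class $a$ generates $H^2(\PM^1)$ and vanishes on $D\times\{\mathrm{pt}\}$. The class $t_i$ preserves the degree in $H^*(\PM^1)$, and acts on $P'$ by $f_i$ because of Lemma \ref{lem:euler} and our choice of $F$. In the same way $x$ acts on $P'$ by $H$.

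By \eqref{eq:exceptional}, $\epsilon=a-b$ is the class of the exceptional divisor. Let $\tau$ be the blow-down, let $j$ be the inclusion of the exceptional divisor, and let $\nu$ be its projection to $D$. The two summands above are embedded by $\tau^*$ and $j_*\nu^*$. The normal bundle of the centre has first Chern class $-x$, so the usual blow-up formulas read
\[
\epsilon\,\tau^*y=j_*\nu^*(y|_D),\qquad \epsilon\,j_*\nu^*y=-\tau^*\mathrm{Gys}(y)-j_*\nu^*(xy).
\]
The maps $\rho$ and $\eta_0$ come from restriction and the Gysin map for the zero section, which lies in $D$. By functoriality, they are also the maps induced on extreme perverse cohomology by restriction and the Gysin map for $D$. This proves \eqref{eq:forms}.

The forms \eqref{eq:forms} are self-adjoint, and their span contains the identity. The algebra they generate contains $1_Y$, $\End(P')$, $\eta$ and $\eta^*$. By \eqref{eq:homY} and \eqref{eq:endY} it is all of $\End(Y\oplus P')$. Thus $\widehat G$ is complete, and its objects include those of $G$.

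\emph{Step 3: removing the invertible part.} Let $\iota$ and $\iota'$ be the restrictions of $\eta\theta$ to $Q$ and $Q'$. Then
\[
\iota^*\iota=h,\qquad \iota'^*\iota=0,\qquad\iota'^*\iota'=h' .
\]
So $e=\iota'h'^{-1}\iota'^*$ is a self-adjoint idempotent of $Y$ with image isomorphic to $Q'$. Put $C=(1-e)Y$. Since $(1-e)\iota=\iota$ and $(1-e)\iota'=0$, multiplying \eqref{eq:homY} and \eqref{eq:endY} by $1-e$ gives (1). As $P$ is a summand of $Q'$, it is a summand of $Y$, which gives (2). The bounds follow from those in Lemma \ref{lem:linearise} and Proposition \ref{prop:polynomial}, together with \eqref{eq:homY} and \eqref{eq:endY}. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:negative}]
For every $p$ there is a non-perverse parity sheaf in type $A$ \cite{Mc}. By the hom formula it has a non-zero endomorphism of negative degree \cite[\S2.4]{LW}. The rings $\End^\bullet(B_w)$ are evenly graded and free over the polynomial ring. External products of indecomposables are indecomposable, and their endomorphism rings are the tensor products. So some indecomposable $B'$ has non-zero endomorphisms $\epsilon_i$ of the degrees $d_i$.

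By Theorem \ref{thm:quotient}, choose an indecomposable $B''$ such that $\End^\bullet(B'')$ surjects onto the free algebra on letters $g_{i,t}$, for $1\le i\le m$ and $1\le t\le N$, modulo words of length greater than $N$. Lift the letters to degree zero. On $B''\boxtimes B'^{\boxtimes N}$ put $a_i=\sum_tg_{i,t}\otimes\epsilon_i^{(t)}$, where $\epsilon_i^{(t)}$ acts on the $t$th copy of $B'$. For $l\le N$, the coefficient of $g_{i_1,1}\cdots g_{i_l,l}$ in the image of a word in the $a_i$ is non-zero exactly when that word is $a_{i_1}\cdots a_{i_l}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tilting}]
It suffices to treat the free $\FM_p$-algebra $A$ on $D$ letters modulo words of length $D$, and then extend scalars. For large $p$, Theorem \ref{thm:quotient} gives $\End^\bullet(B_w)\twoheadrightarrow A$ with $n<p$. This map kills polynomials of positive degree, so it factors through the graded endomorphism ring of the non-equivariant parity sheaf on the flag variety.

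By \cite[Theorems 2.1 and 2.4]{AR}, for $p>n$ the latter ring is the endomorphism ring of an indecomposable tilting object in Soergel's modular category $\mathcal O$. This category is a highest weight subquotient of the category of $\mathrm{SL}_n$-modules. Each indecomposable tilting object of such a subquotient is the image of an indecomposable tilting module $T$, and the induced map on endomorphisms is surjective \cite[\S\S A3--A4]{Do}. Hence $\End(T)\twoheadrightarrow A$.

The module $T$ is a summand of a tensor product of exterior powers of the natural module $V$. As $n<p$, it is a summand of some $V^{\otimes l}$. The map $\Bbbk S_l\to\End_{\mathrm{SL}_n}(V^{\otimes l})$ is surjective \cite{DP}, so the projection onto $T$ lifts to a primitive idempotent $e\in\Bbbk S_l$. Then $e\Bbbk S_le$ surjects onto $\End(T)$.
\end{proof}

\end{document}
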